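# Eynard's formula for spectral curves with arbitrary admissible ramification

Claude

*Autonomous unpublished manuscript*

**Abstract.** Eynard expressed the topological recursion of a spectral curve with simple, regular ramification as an integral over the moduli space of curves. We extend his formula to all smooth admissible spectral curves, so that $x$ may ramify to any order and $y$ may have poles there. For every $r\equiv\pm1 \pmod s$ we construct an explicit cohomological field theory in the tautological Chow ring whose $\psi$-integrals are the Bouchard–Eynard correlators of the $(r,s)$ curve. This proves a conjecture of Borot, Kramer and Schüler.

## 1. Background and results

### 1.1 The recursion

A spectral curve is a Riemann surface with a holomorphic function $x$, a meromorphic function $y$, and a symmetric bidifferential $B$. The only pole of $B$ is a double pole on the diagonal, with leading coefficient $1$. The *standard kernel* in a coordinate $w$ is $dw\,dw'/(w-w')^2$. Curves given by formulas in one coordinate carry this kernel.

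We assume that $dx$ has finitely many zeros $\alpha$, and that near each of them
$$x=x(\alpha)+\frac{z^r}{r},\qquad y\,dx=\sum_{k\ge1}\tau_k z^{k-1}dz .$$
Let $s$ be the least $k$ with $\tau_k\neq0$ and $r\nmid k$. The pair $(r,s)$ is the *type* of $\alpha$. The curve is *regular* if every type is $(2,3)$, and *admissible* if every type satisfies $r\equiv\pm1\pmod s$.

Put $\omega_{0,1}=y\,dx$ and $\omega_{0,2}=B$. For finite sets of points $Z$ and $I=\{z_1,\dots,z_n\}$, put
$$W_g(Z;I)=\sum\prod_L\omega_{g_L,|L|+|I_L|}(L,I_L).$$
The sum runs over partitions of $Z$ into nonempty blocks $L$, decompositions $I=\bigsqcup I_L$, and genera with $|Z|+\sum(g_L-1)=g$. Terms containing $\omega_{0,1}$ are omitted. The Bouchard–Eynard recursion [BHLMR, BE] is
$$\omega_{g,n+1}(z_0,I)=-\sum_\alpha\operatorname*{Res}_{z=\alpha}\Big(\int_\alpha^zB(z_0,\cdot)\Big)\sum_{\emptyset\ne Z\subset\mathfrak f(z)\setminus\{z\}}\frac{W_g(\{z\}\cup Z;I)}{\prod_{w\in Z}\big((y(w)-y(z))\,dx\big)},\tag{1}$$
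where $\mathfrak f(z)$ consists of the $r$ points near $\alpha$ with the same $x$-value as $z$. For $g\ge2$, put
$$F_g=\frac1{2-2g}\sum_\alpha\operatorname*{Res}_{z=\alpha}\ \omega_{g,1}(z)\int_\alpha^z y\,dx .$$
For regular curves these are the Eynard–Orantin invariants.

### 1.2 Eynard's formula

All classes below lie in the tautological Chow ring $R^*(\overline{\mathcal M}_{g,n})\otimes\mathbb C$, which is finite dimensional. We write $[\,\cdot\,]_d$ for the part of codimension $d$, and $\pi$ for a map forgetting marked points.

Let $V_\alpha$ have basis $e_1,\dots,e_{r-1}$. Define the formal Laplace transform at $\alpha$ termwise. For $k=rd+a$ with $d\in\mathbb Z$ and $1\le a<r$, put
$$\langle z^{k-1}dz\rangle_\alpha(u)=\gamma_ku^de_a,\qquad \gamma_a=1,\quad\gamma_{k+r}=k\gamma_k .$$
The transform is zero if $r\mid k$. It satisfies
$$\langle f\,dx\rangle=u\,\langle df\rangle .\tag{2}$$
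Let $E_{\alpha\beta}(u,v)$ be the transform, in both variables, of $B-\delta_{\alpha\beta}\,dz\,dz'/(z-z')^2$.

Given vertex classes $\Lambda^\alpha_{g,n}$, multilinear on $V_\alpha^n$, and forms $\theta_j$ holomorphic near the zeros of $dx$, define
$$\Omega_{g,n}(\theta_1,\dots,\theta_n)=\sum_\Gamma\frac{1}{|\operatorname{Aut}\Gamma|}\,\iota_{\Gamma*}\Big[\prod_{v}\Lambda^{\alpha(v)}_{g(v),n(v)}\prod_{\text{edges}}E(\psi',\psi'')\prod_{j=1}^n\langle\theta_j\rangle(\psi_j)\Big].\tag{3}$$
Here $\Gamma$ runs over stable graphs whose vertices $v$ are coloured by zeros $\alpha(v)$ of $dx$, and $\iota_\Gamma$ is the gluing map. The vector on each half-edge is inserted in the adjacent vertex class.

For a series $A(u)=A(0)\exp(-\sum_{k\ge1}\hat t_ku^k)$, put
$$\kappa[A]=A(0)^{2-2g-n}\exp\sum_{k\ge1}\hat t_k\kappa_k .$$
For a regular curve take $\Lambda^\alpha=\kappa[A_\alpha]$, where $A_\alpha=-\langle dy\rangle_\alpha$. We then call (3) *Eynard's class*. His main theorem [Ey, Theorem 4.1], with standard local kernels and in our normalisation (see also [DOSS]), says that for regular curves
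$$\omega_{g,n}(z_1,\dots,z_n)=\int_{\overline{\mathcal M}_{g,n}}\Omega_{g,n}\big(B(z_1,\cdot),\dots,B(z_n,\cdot)\big),\qquad F_g=\int_{\overline{\mathcal M}_g}\Omega_{g,0}.\tag{4}$$

### 1.3 The best previous results

Formula (4) has been extended to the types $s=r\pm1$.

- For $s=r+1$ the vertex class comes from Witten's $r$-spin class [DNOPS, BKS].
- For $s=r-1$ it comes from Norbury's class $\Theta$ when $r=2$ [N, CN, CGG], and from the class $\Theta^r$ of Chidambaram, Garcia-Failde and Giacchetto in general [CGG].

Borot, Kramer and Schüler conjectured that suitable classes exist for all admissible types with $s<r$ [BKS, Conjecture 7.23]. They should be Chow classes of pure codimension, with gluing and dilaton properties, whose $\psi$-integrals are the correlators of the $(r,s)$ curve. Assuming this, they extended Eynard's formula to all smooth admissible curves.

For $s\ne r\pm1$ the problem is recorded as open in [BBCKS, BCGS]. The classes $\Theta^{r,s}$ of [BCGS] correspond to a different recursion, whose correlators differ from (1) unless $s=r-1$. The paper [BBCKS] studies limits of correlators in families and asks for the corresponding classes and tautological relations. Genlik and Janda [GJ] proved the relations for $s=r-1$ in the Chow ring. For $r=2$ these are the Kazarian–Norbury relations [KN].

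### 1.4 New results

Fix $r\ge2$ and $s\ge1$ with $r\equiv\pm1\pmod s$. Put
$$P_*(w)=\begin{cases}w^r-w&\text{if } r\equiv1\pmod s,\\ 1+w+\dots+w^r&\text{otherwise.}\end{cases}$$
The curve $x=P_*/r$, $y=-w^s/P_*$ is regular (see §4). Let $\Omega^*$ be its Eynard class. For $n\ge1$ and $a\in\{1,\dots,r-1\}^n$, write $|a|=\sum a_j$ and define
$$D=3g-3+n-\frac{s(2g-2+n)-|a|}{r},$$
$$\Upsilon^{r,s}_{g,n}(a)=\big[\Omega^*_{g,n}(w^{a_1-1}dw,\dots,w^{a_n-1}dw)\big]_D .$$
This is zero unless $D$ is a nonnegative integer. It has rational coefficients, because the graph sum is Galois invariant.

An entry $a$ stands for the vector $e_a$, and an entry $k=rd+a$ stands for $\psi^de_a$. Entries divisible by $r$ give zero. For $n=0$, put $\Upsilon_{g,0}=\pi_*\Upsilon_{g,1}(s)/(2g-2)$.

**Theorem 1.** *Let $r\equiv\pm1\pmod s$ and $\Upsilon=\Upsilon^{r,s}$.*

*(a) For $n\geq1$, the class $\Omega^*_{g,n}(w^{a_1-1}dw,\dots,w^{a_n-1}dw)$ vanishes in every codimension greater than $D$.*

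*(b) $\Upsilon$ is a cohomological field theory for the pairing $\delta_{a+b,r}$. That is, it is symmetric, and its pullback by a gluing map is obtained by inserting $\sum_ae_a\otimes e_{r-a}$ at the node.*

*(c) $\Upsilon_{g,n+1}(a,s)=\psi_{n+1}\,\pi^*\Upsilon_{g,n}(a)$.*

*(d) The correlators (1) of the curve $x=z^r/r$, $y=-z^{s-r}$ are*
$$\omega_{g,n}=\sum_{k_j\ge1,\ r\nmid k_j}\ \int_{\overline{\mathcal M}_{g,n}}\Upsilon_{g,n}(k_1,\dots,k_n)\ \prod_{j=1}^n\frac{k_j\gamma_{k_j}\,dz_j}{z_j^{k_j+1}} .\tag{5}$$

This proves the conjecture of [BKS], with explicit tautological classes. We will often use that
$$\Upsilon_{g,n}(k_1,\dots,k_n)\ \text{ is a cycle of dimension }\ \frac{s(2g-2+n)-\sum k_j}{r}.\tag{6}$$

**Theorem 2.** *For an admissible spectral curve and a point $\alpha$ of type $(r,s)$, put $T=\langle y\,dx-\tau_sz^{s-1}dz\rangle_\alpha$ and*
$$\Lambda^\alpha_{g,n}(a)=\sum_{m\ge0}\frac{(-\tau_s)^{2-2g-n-m}}{m!}\,\pi_*\Upsilon^{r,s}_{g,n+m}\big(a,T(\psi_{n+1}),\dots,T(\psi_{n+m})\big).\tag{7}$$
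*With these vertex classes, both formulas in (4) hold.*

The sum (7) is finite by (6). Since $\Upsilon^{2,3}=1$, it equals $\kappa[A_\alpha]$ at a regular point, so Theorem 2 contains Eynard's theorem. The congruence cannot be dropped. For coprime $r,s$ with $s\le r+1$ and $r\not\equiv\pm1\pmod s$, the recursion on the $(r,s)$ curve does not produce symmetric correlators [BBCCN].

For $s=1$ there is a product formula, which extends the Kazarian–Norbury relations to all $r$.

**Corollary 3.** *Let $A(u)=\sum_{k\ge0}(-u)^k\prod_{j=0}^k(rj+1)$ and $K_d=[\kappa[A]]_d$. For $n\ge1$,*
$$\Upsilon^{r,1}_{g,n}(a)=K_{2g-2+n}\,\Upsilon^{r,r+1}_{g,n}(a),\qquad K_d\,\Upsilon^{r,r+1}_{g,n}(a)=0\quad\text{for } d>2g-2+n.$$

**Method.** We put the $(r,s)$ curve in a family, related to those of [BBCKS], that has only two kinds of degeneration in codimension one. Eynard's class extends across both, and hence everywhere by Hartogs' theorem. Reducing to the $A_2$ singularity in codimension one is an idea used by Milanov [M] and Janda [J2]. The only nontrivial tautological relations we assume are Pixton's.

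## 2. Properties of Eynard's class

In this section all curves are regular. Two properties are immediate from (3).

**(P1)** The class $\Omega_{g,n}$ does not depend on the signs of the local coordinates. It depends only on finite jets of the data at the zeros of $dx$, and is holomorphic in families of regular curves. It is unchanged if, near one such zero, we add a function of $x$ to $y$, or a form $f(x)dx$ to some $\theta_j$.

**(P2)** Replacing $(x,y)$ by $(\lambda x,\lambda'y)$, with $B$ and the $\theta_j$ fixed, multiplies the codimension $d$ part of each term of (3) by $\lambda^{g-1-d}\lambda'^{\,2-2g-n}$.

Indeed, the local coordinate is multiplied by $\lambda^{1/2}$. So $\langle\theta\rangle$, $A$ and $E$ become $\lambda^{-1/2}\langle\theta\rangle(u/\lambda)$, $\lambda'\lambda^{-1/2}A(u/\lambda)$ and $\lambda^{-1}E(u/\lambda,v/\lambda)$.

**Lemma 4.** *For $\theta=(\theta_1,\dots,\theta_n)$ and holomorphic $h$,*
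$$\Omega_{g,n+1}(\theta,-y\,dx)=\psi_{n+1}\pi^*\Omega_{g,n}(\theta),\tag{8}$$
$$\frac{d}{d\delta}\,\Omega^{x,y+\delta h}_{g,n}(\theta)=\pi_*\Omega^{x,y+\delta h}_{g,n+1}(\theta,h\,dx).\tag{9}$$

*Proof.* By (2), the last leg carries $\psi_{n+1}C(\psi_{n+1})$, where $C=A_\alpha$ in (8) and $C=\langle dh\rangle_\alpha$ in (9). The factor $\psi_{n+1}$ kills the graphs in which this leg lies on a trivalent rational vertex. The other graphs arise by adding the leg to a vertex of a stable graph with $n$ legs. At that vertex,
$$\psi_{n+1}\psi_i=\psi_{n+1}\pi^*\psi_i,\qquad \kappa[A]=\pi^*\kappa[A]/A(\psi_{n+1}).$$
This proves (8). It also proves (9), because
$$\pi_*\big(\kappa[A]\,\psi\, C(\psi)\big)=\kappa[A]\sum_{k\ge0}\kappa_k\,[u^k]\frac CA=\frac d{d\delta}\Big|_{\delta=0}\kappa[A-\delta C].\qquad\square$$

**Lemma 5.** *Let $x(w)$ be a polynomial of degree $r$. On the forms $f\,dw$ with $\deg f\le r-2$, the classes $\Omega_{g,n}$ satisfy the gluing axioms with the bivector*
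$$\Delta=\frac{x'(w_1)-x'(w_2)}{w_1-w_2}\,dw_1\,dw_2 .$$

*Proof.* Put $\mathcal D\theta=-d(\theta/dx)$, so that $\langle\mathcal D\theta\rangle=-u^{-1}\langle\theta\rangle$ by (2). From $B=d_1d_2\log(w_1-w_2)$ we get $(\mathcal D_1+\mathcal D_2)B=\mathcal D_1\mathcal D_2\Delta$. When $\alpha=\beta$, subtract the same identity for $z^2/2$ in the local coordinate. Taking Laplace transforms gives
$$(u+v)E_{\alpha\beta}(u,v)=\delta_{\alpha\beta}-\langle\Delta\rangle_{\alpha\beta}(u,v).\tag{10}$$

Let $\rho(u)f=(\langle f\,dw\rangle_\alpha)_\alpha$. Setting $v=-u$ in (10) shows that $\rho(0)$ is an isomorphism taking $\Delta$ to the standard bivector, and that $R^{-1}(u)=\rho(u)\rho(0)^{-1}$ is symplectic. So (3) is Givental's action of $R$ on the cohomological field theory $\bigoplus_\alpha\kappa[A_\alpha]$. This action preserves the gluing axioms [PPZ, §2]. The proof there uses the excess intersection formula and is valid in the Chow ring. $\square$

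**Lemma 6** (Pixton's relations). *For $x=w^3/3-\phi w$, $y=-w$ and polynomial forms $\theta_j$, the class $\Omega_{g,n}(\theta)$ is polynomial in $\phi$.*

*Proof.* By (2) and repeated division by $x'$, it suffices to take $\theta_i=w^{j_i}dw$ with $j_i\in\{0,1\}$. At $\alpha=\pm\sqrt\phi$, Gaussian expansion gives
$$\langle w^jdw\rangle_\alpha=(2\alpha)^{-1/2}\alpha^jS_j\Big(\frac{-u}{576\alpha^3}\Big),\qquad S_j(X)=\sum_{m\ge0}\Big(\frac{1+6m}{1-6m}\Big)^{j}\frac{(6m)!}{(2m)!\,(3m)!}(-X)^m .$$
The edge terms are given by (10) with $\Delta=(w_1+w_2)dw_1dw_2$. Thus (3) is the 3-spin graph sum of Pandharipande, Pixton and Zvonkine. Precisely, $[\Omega]_d$ is a constant times $\phi^{(g-1+|j|-3d)/2}$ times their class $\mathcal R^d_{g,j}$.

That class vanishes for $3d>g-1+|j|$, in cohomology by [PPZ, Theorem 1] and in the Chow ring by Janda [J1]. So only nonnegative powers of $\phi$ occur. The powers are integers because $\Omega$ is single valued. $\square$

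## 3. Extending the class across degenerations

Let $(x_t,y_t,B_t)$ be a holomorphic family of curves, for $t$ near a point $t_0$ of a complex manifold. Assume that the curve is regular for $t$ outside a proper analytic subset. We work on a disjoint union of small discs, one around each zero $\alpha$ of $dx_{t_0}$. "Holomorphic" means jointly in the point and in $t$. We call a disc

- an *Airy disc* if $y_t$ is holomorphic on it and $dy_{t_0}(\alpha)\ne0$, where the zero of $dx_{t_0}$ may have any order;
- a *Bessel disc* if $x_{t_0}$ has a zero of order exactly two at $\alpha$, the product $x_ty_t$ is holomorphic, and $d(x_{t_0}y_{t_0})(\alpha)\neq0$.

**Proposition 7.** *Suppose that every disc is an Airy or a Bessel disc. Let $\theta_1,\dots,\theta_n$ be holomorphic forms, with $n\ge1$. Let $\theta_0$ be holomorphic on the Airy discs, with $x_t\theta_0$ holomorphic on the Bessel discs. Then $\Omega_{g,n}(\theta_1,\dots,\theta_n)$ and $\Omega_{g,n+1}(\theta_1,\dots,\theta_n,\theta_0)$ extend holomorphically to $t_0$.*

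*Proof.* By (P1), a holomorphic function or form entering the Laplace transforms may be replaced by its Weierstrass remainder modulo a high power of $x_t'$. The remainder is a polynomial with coefficients holomorphic in $t$. We use this throughout.

**Step 1. It suffices to treat one disc, with a kernel of our choice.** Choose a kernel $\mathring B_t$ on each disc, and put $\mathring B_t=0$ between different discs. The difference $B_t-\mathring B_t$ is holomorphic, so we may replace it by a finite sum of products of holomorphic forms.

Substitute $E=\mathring E+\langle B-\mathring B\rangle$ in (3), expand, and contract the $\mathring E$-edges. As in [Ey], this writes $\Omega$ as a finite sum of gluing pushforwards of products of classes of single discs with kernel $\mathring B$. The new half-edges carry holomorphic forms. Since the graphs are connected and $n\ge1$, every factor has at least one holomorphic insertion other than $\theta_0$.

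**Step 2. Airy discs where $dx_{t_0}$ has at most a double zero.** For a simple zero there is nothing to prove. For a double zero, versality gives a coordinate $w$, holomorphic in $t$, with $x_t=w^3/3-\phi(t)w+\text{const}$. Use its standard kernel. We may take the $\theta_j$ to be monomials, and $y=-w+h$ with $h$ a polynomial of bounded degree.

Regard $\phi$ and the coefficients of $h$ as independent variables. By (3),
$$\Omega=\frac{H}{\phi^kG^l},\qquad G=y'(\sqrt\phi)\,y'(-\sqrt\phi),$$
for a polynomial $H$ and some $k,l\ge0$. By (9), the Taylor coefficients of $\Omega$ at $h=0$ are pushforwards of the classes $\Omega^{x,-w}(\theta,h\,dx,\dots,h\,dx)$. These are polynomial in $\phi$ by Lemma 6. So $\phi^k$ divides every Taylor coefficient of $H$, and hence divides $H$. Since $G\neq0$ at $t_0$, the class extends.

**Step 3. All Airy discs.** By versality we may assume that $x_t$ is a polynomial with monic derivative, and use the standard kernel. So consider all pairs of polynomials $(x,y)$ such that $x'$ is monic of fixed degree, $y$ has bounded degree, and $x'$ and $y'$ have no common zero. By Steps 1 and 2, $\Omega$ is holomorphic on this space wherever $x'$ has at most double zeros. The complement has codimension at least two, so Hartogs' theorem applies.

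**Step 4. The Bessel model.** Let $x=(\zeta^2+\epsilon)/2$ and $y=-\zeta/(\zeta^2+\epsilon)$. Here $E=0$, and the classes
$$\Omega_{g,n}(d\zeta,\dots,d\zeta),\qquad\Omega_{g,n+1}\Big(d\zeta,\dots,d\zeta,\frac{d\zeta}{\zeta^2+\epsilon}\Big)\tag{11}$$
are Laurent polynomials in $\epsilon$. We claim that for $n\ge1$ they are polynomials. For the first class this is the Kazarian–Norbury relation, proved in [CGG, GJ]. We prove both claims by a spectral curve version of the degeneration used in [GJ].

Consider the two-parameter family
$$x=\frac{w^2}2+bw-c\log w,\qquad y=-\frac1w ,$$
with insertions $(dw,\dots,dw)$ or $(dw,\dots,dw,dw/w)$. The branch of the logarithm is irrelevant. By Steps 1 and 3, both classes are holomorphic on $\{c\ne0\}$.

Let $c\to0$ with $b$ near a nonzero value. One critical point $\alpha_1$ tends to $-b$, and all its data stay holomorphic. Near the other critical point $\alpha_2$, put $w=cv$. Then
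$$x=c\,\big(bv-\log v+cv^2/2\big)+\text{const},\qquad y=c^{-1}\big(-1/v\big),$$
and the functions in parentheses define a regular curve near $v=1/b$, also at $c=0$.

In a graph, take a connected component of the part coloured $\alpha_2$. Suppose it has genus $g'$, and $m$ half-edges that are legs or lead to $\alpha_1$. By (P2), rescaling multiplies its codimension $d$ part by $c^{3g'-3+m-d}$. This is bounded, since $d\le3g'-3+m$. Each leg $dw=c\,dv$, and each edge leading to $\alpha_1$, contributes a further factor $c$. There is at least one such leg or edge, because $n\ge1$. So all graphs containing $\alpha_2$ tend to zero.

Both classes therefore extend across $\{c=0,\ b\ne0\}$, and by Hartogs' theorem to all of $\mathbb C^2$. On $c=0$, put $\zeta=w+b$ and $\epsilon=-b^2$, so that $1/w=(\zeta+b)/(\zeta^2+\epsilon)$. By (P1), the two limits are the first class in (11) and $b$ times the second. They are holomorphic at $b=0$, and the classes (11) are even in $b$. This proves the claim.

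**Step 5. All Bessel discs.** Write $x_t=(\zeta^2+\epsilon(t))/2$ with $\epsilon(t_0)=0$, and use the standard kernel in $\zeta$. Only the odd part of $y_t$ matters. By division, it is a nonvanishing holomorphic function of $t$ times $-\zeta/(\zeta^2+\epsilon)+h$, with $h$ holomorphic. By (P2) we may drop the prefactor, and we may take $h$ polynomial. Similarly, $\theta_0$ may be replaced by a multiple of $d\zeta/(\zeta^2+\epsilon)$ plus a polynomial form.

As a function of $(\epsilon,h)$, the class has the form $H/(\epsilon^kG^l)$ with $H$ polynomial and $G=1-\epsilon h'(0)$. Replacing $d\zeta$ by a polynomial form only multiplies the classes (11) by a polynomial in $\psi$. So, by (9) and Step 4, all Taylor coefficients at $h=0$ are polynomial in $\epsilon$. As in Step 2, $\epsilon^k$ divides $H$. Finally, $G=1$ at $t_0$. $\square$

## 4. Proof of Theorem 1(a)–(c)

### 4.1 The family

If $r\equiv1\pmod s$, write $r=Ns+1$ and call this case $+$. Otherwise write $r=Ns+s-1$ and call it case $-$.

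A parameter $t$ consists of a monic polynomial $p(w)$ of degree $s$ and numbers $b,c_1,\dots,c_N$. The parameter space is $\mathbb C^{s+1+N}$, and $t=0$ means $p=w^s$ and $b=c_j=0$. Put $c_0=p(b)$ and
$$q_0=\begin{cases}w-b&(+),\\ (p-c_0)/(w-b)&(-),\end{cases}\qquad q_j=p-c_j\quad(1\le j\le N).$$
The curve is
$$P=\prod_{j=0}^Nq_j,\qquad x=\frac Pr,\qquad y=-\frac pP .$$
At $t=0$ it is the curve of Theorem 1(d). Each $q_j$ divides $p-c_j$, and
$$P=(w-b)^{\pm1}\prod_{j\in J}(p-c_j),\tag{12}$$
where $J=\{1,\dots,N\}$ in case $+$ and $J=\{0,\dots,N\}$ in case $-$.

**Lemma 8.** *If $P'(\alpha)=0$ and $P(\alpha)\ne0$, then $y'(\alpha)\neq0$.*

*Proof.* We have $y'(\alpha)=-p'(\alpha)/P(\alpha)$. If $\alpha\ne b$, the logarithmic derivative of (12) gives
$$0=\frac{\pm1}{\alpha-b}+p'(\alpha)\sum_{j\in J}\frac1{p(\alpha)-c_j},$$
so $p'(\alpha)\ne0$. If $\alpha=b$, we are in case $-$, and $p'(b)=q_0(b)\ne0$. $\square$

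So the curve is regular on the Zariski open set $U$ where $P$ and $P'$ have simple zeros. Let $\Omega^t$ be its Eynard class.

The set $U$ contains a point $t_*$ with $p=w^s$ and $P=P_*$. In case $+$, take $b=0$ and let the $c_j$ be the $N$-th roots of unity. Then $P=w^r-w$. In case $-$, take $b=1$ and let the $c_j$ be the nontrivial $(N+1)$-th roots of unity. Then $P=(w^{r+1}-1)/(w-1)$. Here $(w-1)^2P'=rw^{r+1}-(r+1)w^r+1$ has derivative $r(r+1)w^{r-1}(w-1)$, so $P'$ has simple zeros.

**Proposition 9.** *Let $n\ge1$, and let $\theta_1,\dots,\theta_n$ be polynomial forms. Then $\Omega^t_{g,n}(\theta)$ and $\Omega^t_{g,n+1}(\theta,d\log q_j)$, for $0\le j\le N$, extend to entire functions of $t$.*

*Proof.* By Hartogs' theorem, it suffices to apply Proposition 7 at all $t_0$ outside a set of codimension two. A critical point with $P(\alpha)\ne0$ gives an Airy disc by Lemma 8, and $d\log q_j$ is holomorphic there. It remains to consider the multiple roots $\alpha$ of $P$.

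Suppose first that $c_0,\dots,c_N$ are distinct. Then exactly one factor $q_l$ vanishes at $\alpha$. It has a multiple root there, so $l\in J$ and $p'(\alpha)=0$. In case $+$ we also have $\alpha\neq b$. By (P1), we may replace $y$ near $\alpha$ by
$$y+\frac{c_l}P=-(w-b)^{\mp1}\prod_{i\in J\setminus\{l\}}(p-c_i)^{-1}.$$
This function is holomorphic. Its derivative at $\alpha$ is nonzero, because $p'(\alpha)=0$. So we have an Airy disc. The form $d\log q_j$ is holomorphic on it if $j\neq l$. If $j=l$, we replace it by the holomorphic form $d\log(q_j/P)$, again using (P1).

Now consider a hypersurface $\{c_i=c_l\}$ with $i<l$. It is an affine space, hence irreducible. On a dense Zariski open subset of it, no other two of the $c$'s coincide and none of them is a critical value of $p$. There, every multiple root $\alpha$ of $P$ is double and $p'(\alpha)\ne0$. Since $xy=-p/r$, we have a Bessel disc. The form $x\,d\log q_j$ is a polynomial. The remaining points of these hypersurfaces form a set of codimension at least two. $\square$

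### 4.2 The class at the origin

Give $w$ weight $1$, and give the parameters the weights that make $p$ and $P$ homogeneous of degrees $s$ and $r$. All these weights are positive. By (P2), the function
$$t\longmapsto\big[\Omega^t_{g,n}(w^{a_1-1}dw,\dots,w^{a_n-1}dw)\big]_d$$
is homogeneous of weight
$$r(g-1-d)+(r-s)(2g-2+n)+|a|=r(D-d).$$
It is entire by Proposition 9. So it is zero if $d>D$, it is constant if $d=D$, and it vanishes at $t=0$ if $d<D$. Taking $t=t_*$ proves **(a)** and shows that
$$\Omega^0_{g,n}(w^{a_1-1}dw,\dots,w^{a_n-1}dw)=\Upsilon_{g,n}(a).$$

More generally, let $\theta_{j,t}$ be forms holomorphic near $(w,t)=(0,0)$. Weierstrass division writes each as $f\,dw+h\,dx$ with $\deg f\le r-2$. By (2), we may replace $h\,dx$ by $\psi_j\,dh$ and repeat. At $t=0$, this procedure computes the Laplace transform for $x=w^r/r$, with $e_a=w^{a-1}dw$. Hence
$$\lim_{t\to0}\Omega^t_{g,n}(\theta_{1,t},\dots,\theta_{n,t})=\Upsilon_{g,n}\big(\langle\theta_{1,0}\rangle(\psi_1),\dots,\langle\theta_{n,0}\rangle(\psi_n)\big).\tag{13}$$
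The convergence is locally uniform in any further holomorphic parameters.

The symmetry of $\Upsilon$ is clear from (3). As $t\to0$, the bivector in Lemma 5 tends to $\sum_ae_a\otimes e_{r-a}$. This proves **(b)** for $n\ge1$.

Next, write
$$-y\,dx=\varphi_t+\frac1r\sum_{j=0}^Nc_j\,d\log q_j,\qquad\varphi_t=\frac1r\sum_{j=0}^N\frac{p-c_j}{q_j}\,dq_j .$$
The form $\varphi_t$ is polynomial in $w$ and $t$, and $\varphi_0=w^{s-1}dw$. Insert this in (8) and let $t\to0$. The terms $c_j\,\Omega^t(\theta,d\log q_j)$ tend to zero by Proposition 9. Since $\gamma_s=1$, formula (13) gives **(c)** for $n\ge1$.

It remains to treat $n=0$. Put $Y=\Upsilon_{g,1}(s)$, and let $\pi_i$ forget the $i$-th point of $\overline{\mathcal M}_{g,2}$. By (c) and symmetry, $\psi_2\pi_2^*Y=\psi_1\pi_1^*Y$. Push this forward by $\pi_2$, using that $\psi_1-\pi_2^*\psi$ is the divisor where the two points collide. We get
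$$(2g-1)Y=\psi\,\pi^*\pi_*Y+Y,$$
which is (c) for $n=0$.

Finally, pull $\pi_*Y$ back by a gluing map. The result is a sum over the vertices $v$ that can carry the forgotten point. By (b) and (c), each $v$ contributes $2g(v)-2+n(v)$ times the class required by the gluing axiom. These numbers add up to $2g-2$, which gives (b) for $n=0$. $\square$

## 5. Loop equations and proof of Theorem 1(d)

Consider an admissible curve. If $s=r+1$ at $\alpha$, subtract a constant from $y$ near $\alpha$. This changes neither (1) nor (7), and ensures that $\tau_k=0$ for all $k<s$. For $k\ge1$, put
$$\xi_{\alpha,k}(z_0)=\frac1k\operatorname*{Res}_{z=\alpha}z^{-k}B(z_0,z).$$
By a *system* we mean symmetric forms $\omega_{g,n}$, for $n\ge1$ and $2g-2+n>0$, that are finite sums of products of the $\xi_{\alpha,k}$. For a system, put $X=z^r$ and
$$Q_{g,n}(X,\mu)=\sum_{Z\subset\mathfrak f(z)}X^{|Z|}\,\frac{W_g(Z;I)}{dx^{|Z|}}\prod_{w\in\mathfrak f(z)\setminus Z}\big(\mu+Xy(w)\big),\tag{14}$$
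where $W_g(\emptyset;I)=\delta_{g,0}\delta_{n,0}$. This is a Laurent series in $X$ and a polynomial in $\mu$. We use the following form of the higher loop equations of [BBCCN].

> **(L)** At every $\alpha$, and for all $g,n\ge0$, each monomial $X^l\mu^i$ occurring in $Q_{g,n}$ satisfies $rl+si>s(r-1)$.

**Lemma 10.** *A system satisfying (L) is the one defined by (1).*

*Proof.* Substitute $\mu=-Xy(z)$, which has order $s$ in $z$. By (L), $Q_{g,n}=O(z^{s(r-1)+1})$. Only sets containing $z$ contribute to (14), and therefore
$$\sum_{Z\subset\mathfrak f(z)\setminus\{z\}}\frac{W_g(\{z\}\cup Z;I)}{\prod_{w\in Z}\big((y(w)-y(z))\,dx\big)}=\frac{Q_{g,n}}{\prod_{w\in\mathfrak f(z)\setminus\{z\}}\big(Xy(w)-Xy(z)\big)}\,\frac{dz}z .$$
Since $\gcd(r,s)=1$, the product on the right has order exactly $s(r-1)$. So both sides are holomorphic at $\alpha$.

The term $Z=\emptyset$ is $\omega_{g,n+1}(z,I)$. Multiply by $\int_\alpha^zB(z_0,\cdot)$, take the residue at $\alpha$, and sum over $\alpha$. This operation fixes each $\xi_{\alpha,k}$ and kills holomorphic forms, so we obtain (1). $\square$

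We return to the family of §4. Let $\omega^t_{g,n}$ be its correlators for $t\in U$. By Eynard's theorem and (13), they converge as $t\to0$, locally uniformly on $(\mathbb C^*)^n$, to the right side of (5). By Lemma 10, it suffices to show that this limit satisfies (L).

Fix nonzero $z_1,\dots,z_n$ and $0<\delta<\min|z_j|^r$. For small $t\in U$, define $Q^t_{g,n}$ by (14), using the whole fibre $P^{-1}(X)$ in place of $\mathfrak f(z)$. Then $\mu+Xy(w)=\mu-p(w)$.

**The function $Q^t$ is holomorphic on $|X|\le\delta$.** Poles can occur only at critical values $X_0$ of $P$, and these are nonzero. Define $W^\lambda$ like $W$, but allowing blocks $\omega_{0,1}=(y-\lambda)dx$. Then
$$Q^t=X^r\,W^\lambda_g(P^{-1}(X);I)/dx^r\qquad\text{at }\lambda=-\mu/X .$$
The linear and quadratic loop equations for regular curves [BEO] say that $W^\lambda_h(\{w,\bar w\};I')/dx^2$ is holomorphic at each critical point, for all $h$, $I'$ and $\lambda$. Here $\bar w$ is the local conjugate of $w$.

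The preimage of a small disc around $X_0$ is a union of discs of degree one or two. Give each disc its own variable $X_j$. The resulting function can have poles only along the divisors $X_j=X_0$ that belong to discs of degree two. For such a disc, collect the blocks that meet its pair $\{w,\bar w\}$. This writes the function as a combination of terms $W^\lambda_h(\{w,\bar w\};I')/dx^2$, with coefficients independent of $w$. So there is no pole. Now set all $X_j$ equal to $X$.

**The expansion at $X=0$.** Let $m_j=\deg q_j$. Near $X=0$, the $r$ points of the fibre are distinct and holomorphic in $X$. The $m_j$ points coming from the roots of $q_j$ satisfy $p(w)=c_j+O(X)$. In each term of (14), such a point contributes either $X$ or $\mu-c_j+O(X)$, and the remaining factor is holomorphic and independent of $\mu$. So the coefficient of $X^l$ in $Q^t$ is divisible by
$$\prod_{j=0}^N(\mu-c_j)^{\max(m_j-l,\,0)} .$$

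Let $t\to0$, computing coefficients by Cauchy's formula on $|X|=\delta$. The limit has no negative powers of $X$. Its coefficient of $X^l$ is divisible by $\mu^{i_l}$, where $i_l=\sum_j\max(m_j-l,0)$. It remains to check that $rl+si_l>s(r-1)$.

- If $l=0$ or $l\ge s$, then $rl+si_l\ge rs$.
- If $0<l<s$ in case $+$, then $i_l=N(s-l)$ and $rl+si_l=s(r-1)+l$.
- If $0<l<s$ in case $-$, then $i_l=(N+1)(s-l)-1$ and $rl+si_l=rs-l$.

This proves (L), and completes the proof of Theorem 1. $\square$

## 6. Proof of Theorem 2

We use the conjugation argument of [BBCCN, BKS]. Write $\nu=(\alpha,k)$, and let $\tau_\nu$ be the coefficient $\tau_k$ at $\alpha$. Near $(\alpha,\beta)$, expand
$$B=\Big(\frac{\delta_{\alpha\beta}}{(z-z')^2}+\sum_{k,l\ge1}b_{\alpha k,\beta l}\,z^{k-1}z'^{\,l-1}\Big)dz\,dz' .$$

**Operator form of (L).** For a system $\omega_{g,n}=\sum F_{g,n}[\nu_1,\dots,\nu_n]\prod_j\xi_{\nu_j}(z_j)$, introduce variables $t_\nu$ and put
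$$\mathcal Z=\exp\sum\frac{\hbar^{g-1}}{n!}F_{g,n}[\nu_1,\dots,\nu_n]\,t_{\nu_1}\cdots t_{\nu_n}.$$
For $z$ near $\alpha$, put
$$\mathcal J(z)=y\,dx+\sum_{k\ge1}k\,t_{\alpha,k}\,z^{k-1}dz+\hbar\sum_\nu\xi_\nu(z)\,\partial_\nu .$$
The contraction of $\mathcal J(z)$ with $\mathcal J(z')$ is $\hbar B(z,z')$. Wick's theorem therefore defines the operator
$$\widehat Q=\prod_{w\in\mathfrak f(z)}\big(\mu+X\mathcal J(w)/dx\big)$$
and gives $\mathcal Z^{-1}\widehat Q\mathcal Z=\sum\hbar^gQ_{g,n}/n!$, with each $\xi_\nu(z_j)$ replaced by $t_\nu$. So (L) says that the coefficients of $X^l\mu^i$ in $\widehat Q$ with $rl+si\le s(r-1)$ annihilate $\mathcal Z$.

**Conjugation.** Let $\mathcal Z^0$ and $\mathcal J^0$ belong to the disjoint union, over $\alpha$, of the curves $x=z^r/r$, $y\,dx=\tau_sz^{s-1}dz$. Their correlators are (5) multiplied by $(-\tau_s)^{2-2g-n}$, and they satisfy (L) by §5. Put
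$$\mathcal U=\exp\Big(\sum_\alpha\sum_{k>s}\frac{\tau_{\alpha,k}}k\,\partial_{\alpha,k}+\frac\hbar2\sum\frac{b_{\alpha k,\beta l}}{kl}\,\partial_{\alpha,k}\partial_{\beta,l}\Big),$$
treating the coefficients in the exponent as formal variables for now. Near $\beta$ we have
$$\xi_{\alpha,k}=\delta_{\alpha\beta}\,z^{-k-1}dz+\frac1k\sum_lb_{\alpha k,\beta l}\,z^{l-1}dz,$$
so $\mathcal U\mathcal J^0\mathcal U^{-1}=\mathcal J$. Hence $\mathcal U\mathcal Z^0$ satisfies the constraints of the given curve.

**The graph sum.** By Wick's theorem, $\log(\mathcal U\mathcal Z^0)$ is a sum over connected graphs. The vertices carry the coefficients of $\log\mathcal Z^0$, the edges carry $\hbar\, b_{\alpha k,\beta l}/(kl)$, and the legs carry $t_\nu$. There are also extra leaves carrying $\tau_l/l$ with $l>s$.

Suppose that a vertex of genus $h$ has $n'$ half-edges and legs, with indices $k_i$, and extra leaves with indices $l_j$. By (6), it contributes only if
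$$\sum_ik_i+\sum_j(l_j-s)=s(2h-2+n').\tag{15}$$
So every vertex is stable without its extra leaves, and only finitely many terms occur for each $(g,n)$. We may therefore give the formal variables their numerical values. The terms with $n\geq1$ form a system satisfying (L). By Lemma 10, they are the correlators (1).

Now insert (5) at each vertex. The factors $k\gamma_k$ turn the legs into $\langle B(z_j,\cdot)\rangle$, the edges into $E$, and the extra leaves into $T$. This gives (4) with the vertex classes (7), except that the $\psi$-classes of the half-edges and legs are taken before the extra points are forgotten.

The difference $\psi_i-\pi^*\psi_i$ is a sum of boundary divisors, on which the point $i$ and some extra points lie on a rational tail. By Theorem 1(b), the restriction of $\Upsilon(a,T,\dots,T)$ to such a divisor is a sum of terms with a factor $\Upsilon_{0,2+m}(a_i,a',T,\dots,T)$. This factor has negative dimension by (6), so it vanishes. This proves the formula for $\omega_{g,n}$.

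**The free energies.** Let $\Phi_g=\int\Omega_{g,0}$ for $g\ge2$. It is the same graph sum without legs, and it is homogeneous of degree $2-2g$ in all the $\tau_{\alpha,k}$. We claim that
$$F_{g,1}[\alpha,k]=k\,\frac{\partial\Phi_g}{\partial\tau_{\alpha,k}}\qquad(k\ge s).$$
For $k>s$, the derivative turns an extra leaf into a leg. For $k=s$, equation (15) and $g\ge2$ show that the vertex carrying the leg stays stable when the leg and the extra leaves are removed. Suppose that this vertex has genus $h$ and $m$ other points, counting extra leaves. By Theorem 1(c), the leg multiplies its weight by $s(2h-2+m)/(-\tau_s)$. This is the effect of $s\,\partial/\partial\tau_s$ on $(-\tau_s)^{2-2h-m}$, which proves the claim.

Euler's identity now gives
$$(2-2g)\Phi_g=\sum_{\alpha,k}\frac{\tau_{\alpha,k}}k\,F_{g,1}[\alpha,k]=\sum_\alpha\operatorname*{Res}_{z=\alpha}\ \omega_{g,1}(z)\int_\alpha^zy\,dx=(2-2g)F_g .$$
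The constant subtracted from $y$ in §5 does not affect these residues, because $F_{g,1}[\alpha,r]=0$. $\square$

## 7. Proof of Corollary 3

In the family with $s=1$, take the parameter $t_0$ with $p=w$ and $P=w^r+1$. The only critical point is $w=0$, and it lies in an Airy disc, with $y=-w/(1+w^r)$. By Step 3 of Proposition 7, we may compute $\Omega^{t_0}$ as a limit along any regular polynomial deformation of $x$ and of a sufficiently high jet of $y$.

Deform $x$ to a polynomial with simple critical points, and put $\mathcal If=\int_0^wf\,dx$. Write $A=\sum A_ku^k$. For large $M$, take
$$\tilde y=-\sum_{k\le M}A_k\,\mathcal I^k(w).$$
When $x'=w^{r-1}$, this equals $-\sum_{k\le M}(-1)^kw^{rk+1}$, as required. By (2), we have $-\langle d\tilde y\rangle_\alpha=A(u)\langle dw\rangle_\alpha$ modulo $u^{M+1}$ at every critical point. The class $\kappa[A]$ is multiplicative in $A$ and on boundary strata, so
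$$\Omega^{x,\tilde y}=\kappa[A]\,\Omega^{x,-w}.$$

In the family with $s=r+1$ we have $y=-(w-b)-c_0/P$, which is equivalent to $-w$ by (P1). So $\Omega^{x,-w}$ tends to $\Upsilon^{r,r+1}$, and
$$\Omega^{t_0}_{g,n}(w^{a_1-1}dw,\dots,w^{a_n-1}dw)=\kappa[A]\,\Upsilon^{r,r+1}_{g,n}(a).$$
By §4.2, the left side equals $\Upsilon^{r,1}_{g,n}(a)$ in codimension $D$ and vanishes above it. The values of $D$ for $s=1$ and $s=r+1$ differ by $2g-2+n$. Both assertions follow. $\square$

## References

- [BBCCN] G. Borot, V. Bouchard, N. K. Chidambaram, T. Creutzig, D. Noshchenko, *Higher Airy structures, W algebras and topological recursion*, arXiv:1812.08738.
- [BBCKS] G. Borot, V. Bouchard, N. K. Chidambaram, R. Kramer, S. Shadrin, *Taking limits in topological recursion*, arXiv:2309.01654.
- [BCGS] V. Bouchard, N. K. Chidambaram, A. Giacchetto, S. Shadrin, *Theta classes: generalized topological recursion, integrability and W-constraints*, arXiv:2505.11291.
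- [BE] V. Bouchard, B. Eynard, *Think globally, compute locally*, JHEP 02 (2013), 143.
- [BEO] G. Borot, B. Eynard, N. Orantin, *Abstract loop equations, topological recursion and new applications*, Commun. Number Theory Phys. 9 (2015).
- [BHLMR] V. Bouchard, J. Hutchinson, P. Loliencar, M. Meiers, M. Rupert, *A generalized topological recursion for arbitrary ramification*, arXiv:1208.6035.
- [BKS] G. Borot, R. Kramer, Y. Schüler, *Higher Airy structures and topological recursion for singular spectral curves*, Ann. Inst. H. Poincaré D 11 (2024). Numbering as in arXiv:2010.03512.
- [CGG] N. K. Chidambaram, E. Garcia-Failde, A. Giacchetto, *Relations on $\overline{\mathcal M}_{g,n}$ and the negative $r$-spin Witten conjecture*, arXiv:2205.15621.
- [CN] L. Chekhov, P. Norbury, *Topological recursion with hard edges*, Internat. J. Math. 30 (2019).
- [DNOPS] P. Dunin-Barkowski, P. Norbury, N. Orantin, A. Popolitov, S. Shadrin, *Dubrovin's superpotential as a global spectral curve*, J. Inst. Math. Jussieu 18 (2019).
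- [DOSS] P. Dunin-Barkowski, N. Orantin, S. Shadrin, L. Spitz, *Identification of the Givental formula with the spectral curve topological recursion procedure*, Comm. Math. Phys. 328 (2014).
- [Ey] B. Eynard, *Invariants of spectral curves and intersection theory of moduli spaces of complex curves*, arXiv:1110.2949.
- [GJ] D. Genlik, F. Janda, *From 3-spin to negative $r$-spin: limits of cohomological field theories and tautological relations*, arXiv:2609.36509.
- [J1] F. Janda, *Relations on $\overline M_{g,n}$ via equivariant Gromov–Witten theory of $\mathbb P^1$*, Algebr. Geom. 4 (2017).
- [J2] F. Janda, *Frobenius manifolds near the discriminant and relations in the tautological ring*, Lett. Math. Phys. 108 (2018).
- [KN] M. Kazarian, P. Norbury, *Polynomial relations among kappa classes on the moduli space of curves*, arXiv:2112.11672.
- [M] T. Milanov, *Analyticity of the total ancestor potential in singularity theory*, Adv. Math. 255 (2014).
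- [N] P. Norbury, *A new cohomology class on the moduli space of curves*, arXiv:1712.03662.
- [PPZ] R. Pandharipande, A. Pixton, D. Zvonkine, *Relations on $\overline{\mathcal M}_{g,n}$ via 3-spin structures*, J. Amer. Math. Soc. 28 (2015).
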